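\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\def\P{{\mathbb P}}
\def\E{{\mathbb E}}
\def\R{{\mathbb R}}
\def\eps{\varepsilon}
\def\LL{{\mathcal L}}
\def\TT{{\mathcal T}}
\def\HH{{\mathfrak H}}

\begin{document}
\allowdisplaybreaks

\title{\bf Sharp Alt--Caffarelli--Friedman inequality and two-phase boundary estimates for non-local operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $d\ge2$ and $0<\beta<\alpha<2$, and let $\LL^b$ be the fractional Laplacian $\Delta^{\alpha/2}$ perturbed by a non-local operator of order $\beta$ with a bounded measurable coefficient. Take two bounded $\LL^b$-harmonic functions that live, near a point, on arbitrary disjoint open sets. We prove that the product of their suprema over the ball of radius $r$ is at most
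$$C r^\alpha\exp\Big(-c\int_r^R\eps(t)^2\,\frac{dt}t\Big),$$
where $\eps(t)$ measures the distance of the two sets from complementary half-spaces at scale $t$. Both exponents, $\alpha$ and $2$, are optimal. The estimate comes from an almost monotonicity formula of Alt--Caffarelli--Friedman type with the sharp scaling. As consequences we obtain the fractional Friedland--Hayman inequality $\gamma_1+\gamma_2\ge\alpha$ with quadratic stability, a two-phase gradient estimate, and the rectifiability of the set where the rate $r^\alpha$ is attained. A version without the remainder term holds, with constant one, for every L\'evy process.
\end{abstract}

\section{Introduction}

Let $d\ge2$ and $0<\beta<\alpha<2$, and write $\Box_zf(x):=f(x+z)+f(x-z)-2f(x)$. Given a bounded measurable function $b(x,z)$ that is even in $z$, put
$$
\LL^bf(x):=\frac12\int_{\R^d}\Box_zf(x)\,j^b(x,z)\,dz,\qquad
j^b(x,z):=\frac{\mathcal A(d,-\alpha)}{|z|^{d+\alpha}}+\frac{\mathcal A(d,-\beta)\,b(x,z)}{|z|^{d+\beta}},
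$$
with the usual normalizing constants. Thus $\LL^b=\Delta^{\alpha/2}+\mathcal S^b$, where $\mathcal S^b$ has order $\beta$. When $j^b\ge0$, Chen and Wang \cite{CW} constructed a conservative Feller process $X^b$ generated by $\LL^b$. The process $X:=X^0$ is the isotropic $\alpha$-stable process.

Chen, Ren and Yang \cite{CRY} proved a boundary Harnack principle (BHP) for $\LL^b$ in $\kappa$-fat open sets, and they compared $|\nabla u|$ with $u$ divided by the distance to the boundary. For $\Delta^{\alpha/2}$ such results go back to \cite{Bo,BKN}. The BHP is now known in arbitrary open sets, by \cite{BKK} for $\Delta^{\alpha/2}$ and by Cao and Chen \cite{CC} for operators with measurable coefficients. These theorems show that a single rate of decay governs all positive harmonic functions at a boundary point, but they do not say what that rate can be. In smooth domains it is the power $\alpha/2$ of the distance; see \cite{CY,GR}. In Lipschitz domains there are estimates in an $L^2$-averaged sense \cite{CFR}. This paper gives a sharp pointwise constraint on the rate that holds in all open sets.

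For the Laplacian, the constraint is that the rates on the two sides of a boundary cannot both be slow. Friedland and Hayman \cite{FH} showed that positive homogeneous harmonic functions on disjoint cones, with zero boundary values, have degrees satisfying $\gamma_1+\gamma_2\ge2$. This is the basis of the Alt--Caffarelli--Friedman (ACF) monotonicity formula \cite{ACF} and of its almost monotone versions \cite{CJK}, which bound the product of the two gradients at an interface. In the plane there is a refinement involving Carleson's $\eps^2$-function; see \cite{BCGJ}. Quadratic remainders in higher dimensions were obtained only recently, by Allen, Kriventsov and Neumayer \cite{AKN1} and by Fleschler, Tolsa and Villa \cite{FTV}, from quantitative Faber--Krahn inequalities.

For $\Delta^{\alpha/2}$, Terracini, Verzini and Zilio \cite{TVZ1,TVZ2} used the extension to $\R^{d+1}_+$ to prove an ACF formula with the exponent
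$$\nu^{\rm ACF}:=\inf\tfrac12(\gamma_1+\gamma_2)\in(0,\alpha/2].$$
Here the infimum runs over the degrees of homogeneous $\alpha$-harmonic functions on two disjoint cones. Terracini, Tortone and Vita \cite{TTV} showed that $\nu^{\rm ACF}\to1$ as $\alpha\to2$. Whether $\nu^{\rm ACF}=\alpha/2$ was left open in these papers. We prove this equality, together with the optimal remainder term. The proof uses neither an extension nor symmetrization, and so it applies to operators for which these tools do not exist.

We write $\tau_D:=\inf\{t\ge0:X^b_t\notin D\}$ and $\delta_D(x):={\rm dist}(x,D^c)$. The Lebesgue measure of $E$ is $|E|$. A bounded Borel function $u$ is \emph{regular harmonic} in a bounded open set $D$ with respect to $X^b$ if $u(x)=\E_x u(X^b_{\tau_D})$ for $x\in D$.

\begin{defi}
Let $\HH$ be the family consisting of $\emptyset$, $\R^d$ and the open half-spaces whose boundary contains $0$. For disjoint Borel sets $D_1,D_2$ and a ball $B=B(z,r)$, put
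$$
\eps(z,r):=\min_{H\in\HH}\frac{|(D_1\triangle(z+H))\cap B|+|(D_2\triangle(z+H^c))\cap B|}{|B|}.
$$
\end{defi}

Note that $\eps\le2$, and that $\eps(z,r)\le2^d\eps(z,t)$ for $r\le t\le2r$. The sets $\emptyset$ and $\R^d$ are included because of a non-local effect. As a cone shrinks to a ray, its degree stays below $\alpha$, while the degree of the complementary cone may tend to $0$.

\medskip
\noindent\textbf{Assumption 1.} The function $b$ is measurable and even in $z$, $\|b\|_\infty\le M_1$, and $j^b\ge0$.

\begin{thm}[Two-phase boundary estimate]\label{T:main}
Suppose Assumption 1 holds. There are positive constants $R_0\le1$ and $C_1$, depending only on $d,\alpha,\beta,M_1$, and $\kappa=\kappa(d,\alpha)>0$ with the following property. Let $D_1,D_2$ be disjoint open sets, $z_0\in\R^d$ and $0<R\le R_0$. For $i=1,2$, let $u_i$ be bounded, regular harmonic in $D_i\cap B(z_0,2R)$ with respect to $X^b$, and zero in $B(z_0,2R)\setminus D_i$. Then for $0<r\le R$ and $x,y\in B(z_0,r)$,
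\begin{equation}\label{e:main}
|u_1(x)u_2(y)|\le C_1\|u_1\|_\infty\|u_2\|_\infty\Big(\frac rR\Big)^{\alpha}\exp\Big(-\kappa\int_r^R\eps(z_0,t)^2\,\frac{dt}t\Big).
\end{equation}
\end{thm}

In particular $u_1(x)u_2(y)=O(|x-y|^\alpha)$ near $z_0$, however irregular the two sets are. The corresponding gradient bound is Corollary \ref{C:grad}. The remainder term yields a non-local counterpart of the rectifiability theorem of \cite{AKN2}.

\begin{thm}\label{T:rect}
In the setting of Theorem \ref{T:main}, let
$$\Sigma:=\Big\{z\in B(z_0,R):\ \limsup_{r\to0}\,r^{-\alpha}\sup_{B(z,r)}|u_1|\,\sup_{B(z,r)}|u_2|>0\Big\}.$$
At every $z\in\Sigma$, both $D_1$ and $D_2$ have density $1/2$ and $\int_0^1\eps(z,t)^2\,dt/t<\infty$. The set $\Sigma$ is countably $(d-1)$-rectifiable.
\end{thm}

These theorems are deduced from an ACF formula for L\'evy processes. Let $Y$ be a L\'evy process with $Y_0=0$, and let $P_tf(x):=\E f(x+Y_t)$.

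\begin{defi}
Let $K\ge0$. A Borel function $u\ge0$ is \emph{$K$-subharmonic} for $Y$ if $u\le P_tu+Kt<\infty$ on $\R^d$ for all $t>0$. For such a function we put
$$N_r(u):=P_{r^\alpha}u(0)+Kr^\alpha.$$
\end{defi}

This is the semigroup form of the inequality $Lu\ge-K$, where $L$ is the generator of $Y$.

\medskip
\noindent\textbf{Assumption 2.} The process $Y$ is symmetric, and for some $\Lambda\ge1$ its densities satisfy
$$\Lambda^{-1}t\,(t^{1/\alpha}+|x|)^{-d-\alpha}\le p_t(x)\le\Lambda t\,(t^{1/\alpha}+|x|)^{-d-\alpha}\qquad\hbox{for }t>0,\ x\in\R^d.$$

This holds for $X$, and more generally whenever the L\'evy measure has an even density comparable to $|z|^{-d-\alpha}$; see \cite{CK}.

\begin{thm}[Almost monotonicity with remainder]\label{T:ACF}
Suppose Assumption 2 holds. Let $D_1,D_2$ be disjoint Borel sets, and let $u_i$ be $K_i$-subharmonic for $Y$ and zero outside $D_i$. Put
$$\Phi(r):=r^{-\alpha}N_r(u_1)N_r(u_2).$$
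There are positive constants $C_2$ and $\kappa$, depending only on $d,\alpha,\Lambda$, such that
$$
\Phi(r)\le C_2\,\Phi(R)\exp\Big(-\kappa\int_r^R\eps(0,t)^2\,\frac{dt}t\Big)\qquad\hbox{for }0<r\le R.
$$
\end{thm}

We do not claim exact monotonicity, that is, that one can take $C_2=1$.

By \cite[Theorem 3.2]{BB}, every non-empty open cone $\Gamma$ with vertex $0$ carries a non-zero, locally bounded function $M_\Gamma\ge0$ that vanishes outside $\Gamma$ and is regular harmonic for $X$ in all bounded open subsets of $\Gamma$. It is unique up to a factor and homogeneous of some degree $\gamma(\Gamma)\in[0,\alpha)$. A half-space has degree $\alpha/2$.

\begin{cor}[Fractional Friedland--Hayman inequality]\label{C:FH}
For disjoint non-empty open cones $D_1,D_2$ with vertex $0$,
$$\gamma(D_1)+\gamma(D_2)\ge\alpha+\kappa\,\eps(0,1)^2,\qquad\kappa=\kappa(d,\alpha)>0.$$
Hence $\nu^{\rm ACF}=\alpha/2$. If $\gamma(D_1)+\gamma(D_2)=\alpha$, then the cones are complementary half-spaces up to null sets.
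\end{cor}

The inequality behind all of this needs no assumption on the process.

\begin{thm}\label{T:Levy}
Let $Y$ be any L\'evy process in $\R^d$, and let $u_1,u_2$ be $0$-subharmonic for $Y$ with $u_1u_2\equiv0$. Then for every $t>0$ and every integer $m\ge1$,
$$
m\,\E u_1(Y_t)\,\E u_2(Y_t)\le\E\Big[\max_{1\le k\le m}u_1(Y_{kt})\Big]\,\E\Big[\max_{1\le k\le m}u_2(Y_{kt})\Big].
$$
\end{thm}

The method is combinatorial. Any two times of a random walk play a match, which is decided by whether the increment between them lies in $D_1$ or in $D_2$. At most one time wins all its matches, and this gives Theorem \ref{T:Levy}. For complementary half-spaces the winner is the time of the minimum, and the argument becomes the classical decomposition behind Sparre Andersen's identity \cite{SA}; see \cite{GS} for related multidimensional factorizations. For other sets, three times can beat one another cyclically, as in Condorcet's paradox. The remainder term counts such cycles over all scales. Bounding the frequency of cycles from below by a distance to the transitive rules is in the spirit of Kalai's quantitative Arrow theorem \cite{Ka}, although the proof here is different.

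Section \ref{S:2} collects the known estimates that we use, and Section \ref{S:3} proves Theorem \ref{T:Levy}. Section \ref{S:4} relates cycles to $\eps^2$. Theorem \ref{T:ACF} and Corollary \ref{C:FH} are proved in Section \ref{S:5}, and the results on $\LL^b$ in Section \ref{S:6}. Section \ref{S:7} contains examples, including the optimality of the exponents. Unnumbered constants $c,C$ may change from line to line. They depend only on the parameters in the statement being proved, and $f\asymp g$ means $cg\le f\le Cg$.

\section{Preliminaries}\label{S:2}

Suppose Assumption 2 holds and $u$ is $K$-subharmonic. Then
\begin{equation}\label{e:N}
N_r(u)\asymp r^\alpha\Big(K+\int_{\R^d}\frac{u(y)\,dy}{(r+|y|)^{d+\alpha}}\Big).
\end{equation}
Since $u\le P_{r^\alpha}u+Kr^\alpha$, it follows that
\begin{equation}\label{e:sup}
\sup_{B(0,8r)}u\le CN_r(u),\qquad\hbox{and}\qquad N_t(u)\asymp N_r(u)\quad\hbox{for }r\le t\le8r.
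\end{equation}
The process $r^{-1}Y_{r^\alpha t}$ satisfies Assumption 2 with the same $\Lambda$. For this process the function $u(r\,\cdot)$ is $Kr^\alpha$-subharmonic, and its quantity $N_t$ equals $N_{rt}(u)$. We refer to this as scaling.

The densities of the isotropic stable process $X$ also satisfy the standard bounds
\begin{equation}\label{e:der}
|\partial_tp_t|\le Ct^{-1}p_t,\qquad|\nabla^2p_t|\le Ct^{-2/\alpha}p_t.
\end{equation}
They follow from scaling and from the subordination identity $\nabla p^{(d)}_t(x)=-2\pi x\,p_t^{(d+2)}(|x|)$ between the densities in dimensions $d$ and $d+2$.

For a bounded open set $D$, let
$$G^b_Df(x):=\E_x\int_0^{\tau_D}f(X^b_t)\,dt,\qquad s^b_D:=G^b_D1,\qquad s_D:=s^0_D.$$
The function $s_D$ vanishes outside $D$. By the Markov property it is $1$-subharmonic for $X$.

Now suppose Assumption 1 holds. By \cite{CW}, Dynkin's formula for $X^b$ holds on $C_c^\infty(\R^d)$, and $X^b$ has the L\'evy system $(j^b(x,y-x)\,dy,\,t)$. By \cite[Lemma 4.2]{CY}, restated in \cite[Lemma 3.3]{CRY}, every open set $D$ of diameter at most $2$ satisfies
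\begin{equation}\label{e:green}
G^b_Df(x)\le C\int_D|x-y|^{\alpha-d}f(y)\,dy\qquad\hbox{for }f\ge0.
\end{equation}
Finally, let $\rho\le1$ and let $U\subset B(z,2\rho)$ be open. A standard cutoff $\phi$ for $B(z,\rho)$ in $B(z,2\rho)$ has $|\LL^b\phi|\le C\rho^{-\alpha}$. Hence Dynkin's formula gives
\begin{equation}\label{e:exit}
\P_x\big(X^b_{\tau_U}\notin B(z,2\rho)\big)\le C\rho^{-\alpha}s^b_U(x)\qquad\hbox{for }x\in B(z,\rho).
\end{equation}

\section{Two-phase inequality for L\'evy processes}\label{S:3}

Let $D_1,D_2$ be disjoint Borel sets. Let $S_0=0$ and $S_k=\xi_1+\dots+\xi_k$, where the steps $\xi_k$ are independent and identically distributed.

\begin{defi}\label{D:beat}
Let $0\le j<l$. We say that $j$ \emph{beats} $l$ if $S_l-S_j\in D_1$, and that $l$ \emph{beats} $j$ if $S_l-S_j\in D_2$. A \emph{winner} of a set $I$ of indices is an element of $I$ that beats every other element of $I$.
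\end{defi}

Because $D_1\cap D_2=\emptyset$, two indices never beat each other. In particular, a set has at most one winner.

\medskip
\noindent{\bf Proof of Theorem \ref{T:Levy}.}
Take $S_k=Y_{kt}$ and $D_i=\{u_i>0\}$. Iterating the inequality $u_i\le{\bf1}_{D_i}P_tu_i$ gives
\begin{equation}\label{e:iter}
\E u_i(S_1)\le\E\big[u_i(S_k);\ S_1,\dots,S_k\in D_i\big]\qquad\hbox{for }k\ge1.
\end{equation}
For $1\le k\le m$, let $W_k$ be the event that $k$ is a winner of $\{0,\dots,m+1\}$. The walks $(S_{k+j}-S_k)_{j\ge0}$ and $(S_k-S_{k-j})_{0\le j\le k}$ are independent, and each has the law of $S$. The event $W_k$ says that the first stays in $D_1$ at times $1,\dots,m+1-k$ and the second stays in $D_2$ at times $1,\dots,k$. So by \eqref{e:iter},
$$\E u_1(S_1)\,\E u_2(S_1)\le\E\big[u_1(S_{m+1}-S_k)\,u_2(S_k);\ W_k\big].$$
Put $U_k:=\max_{k\le l\le m}u_1(S_{m+1}-S_l)$, $V_k:=\max_{1\le j\le k}u_2(S_j)$ and $V_0:=0$. The events $W_k$ are disjoint, $U_k$ decreases and $V_k$ increases. Summing over $k$, we get
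$$
m\,\E u_1(S_1)\,\E u_2(S_1)\le\E\max_{1\le k\le m}U_kV_k\le\sum_{k=1}^m\E\big[U_k(V_k-V_{k-1})\big].
$$
Since $U_k$ is independent of $V_k-V_{k-1}$, the last sum is at most $\E U_1\,\E V_m$. Reversing the order of the steps shows that $\E U_1=\E\max_{1\le k\le m}u_1(S_k)$. \qed

\section{Stability of half-spaces}\label{S:4}

Let $Q$ be a bounded open convex set with $Q=-Q$. For a Borel set $E$, define
$$
\TT_Q(E):=\big\{(x,y):\ x,y,x+y\in Q,\ \ {\bf1}_E(x)={\bf1}_E(y)\ne{\bf1}_E(x+y)\big\}.
$$
Pairs of increments in this set will produce cycles in Section \ref{S:5}.

\begin{lemma}\label{L:qual}
If $|\TT_Q(E_n)|\to0$, then a subsequence of ${\bf1}_{E_n}$ converges in $L^1(Q)$ to ${\bf1}_H$ for some $H\in\HH$.
\end{lemma}

\begin{proof}
Let $f={\bf1}_E$ and $T_y:=\{x:(x,y)\in\TT_Q(E)\}$. Fix $y\in Q$. On $(Q\cap(Q-y))\setminus T_y$, the function $f(\cdot+y)-f$ is non-negative if $y\in E$ and non-positive if $y\notin E$. Hence, for $\phi\in C_c^\infty(Q)$ with $0\le\phi\le1$ and for small $|y|$,
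$$
\int\phi\,|f(\cdot+y)-f|\le\Big|\int\phi\,\big(f(\cdot+y)-f\big)\Big|+2|T_y|\le C_\phi|y|+2|T_y|.
$$
Let $f_\rho(x)$ be the mean of $f$ over $B(x,\rho)$. Averaging over $|y|<\rho$ gives
$$\int\phi\,|f-f_\rho|\le C_\phi\rho+C\rho^{-d}|\TT_Q(E)|.$$
The Lipschitz constant of $f_\rho$ is at most $C/\rho$. Therefore the sequence ${\bf1}_{E_n}$ is precompact in $L^1(Q)$. Any limit is an indicator $f={\bf1}_E$ with $|\TT_Q(E)|=0$.

For this limit, $f(\cdot+y)-f$ has a.e.\ one sign on $Q\cap(Q-y)$ for almost every $y\in Q$. By continuity of translations in $L^1$, the same is true for every $y\in Q$. Thus each distributional derivative $\partial_ef$ has one sign in $Q$. The closed convex cone $\mathcal C:=\{e:\partial_ef\ge0\hbox{ in }Q\}$ therefore satisfies $\mathcal C\cup(-\mathcal C)=\R^d$. Such a cone is either $\R^d$ or a half-space $\{e:e\cdot\nu\ge0\}$.

Since $Q$ is convex, either $f$ is constant in $Q$, or $E$ agrees a.e.\ in $Q$ with $\{x\cdot\nu>t\}$ for a hyperplane $\{x\cdot\nu=t\}$ that meets $Q$. In the second case, suppose $t\ne0$ and choose $w\in Q$ with $w\cdot\nu$ strictly between $t$ and $2t$. Then almost all pairs near $(w/2,w/2)$ belong to $\TT_Q(E)$, a contradiction. Hence $t=0$.
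\end{proof}

The definition of $\TT_Q(E)$ is invariant under linear maps. This lets us apply Lemma \ref{L:qual} a second time, after stretching, and obtain a quadratic bound.

\begin{lemma}\label{L:quad}
Let $B=B(0,1)$. There is $c=c(d)>0$ such that every Borel set $E$ satisfies
$$|\TT_B(E)|\ge c\min_{H\in\HH}|(E\triangle H)\cap B|^2.$$
\end{lemma}

\begin{proof}
Suppose not. Then there are sets $E_n$ whose minima $\eta_n$ are positive and satisfy $|\TT_B(E_n)|=o(\eta_n^2)$. By Lemma \ref{L:qual}, $\eta_n\to0$. After rotating, taking complements and passing to a subsequence, we may assume that all the minima are attained at the same set $H$, which is $\emptyset$ or $\{x_d>0\}$.

Put $F_n:=(E_n\triangle H)\cap B$ and let $w\in F_n$. Consider the points $x\in B(w/2,1/2)$ with
$${\bf1}_H(x)={\bf1}_H(w-x)={\bf1}_H(w).$$
Their measure is at least $c_0$ if $H=\emptyset$, and at least $c_0|w_d|$ if $H=\{x_d>0\}$, where $c_0=c_0(d)>0$. Discard those for which $x$ or $w-x$ lies in $F_n$, a set of measure at most $2\eta_n$. For the remaining points, $(x,w-x)\in\TT_B(E_n)$.

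If $H=\emptyset$, this gives $|\TT_B(E_n)|\ge\eta_n(c_0-2\eta_n)$, which is impossible. So $H=\{x_d>0\}$, and with $L:=3/c_0$ we obtain
\begin{equation}\label{e:slab}
|F_n\cap\{|x_d|\ge L\eta_n\}|\le|\TT_B(E_n)|/\eta_n=o(\eta_n).
\end{equation}
Write $x=(\tilde x,x_d)$. Let $E_n'$ and $B_n'$ be the images of $E_n$ and $B$ under $x\mapsto(\tilde x,x_d/\eta_n)$, and let $Q:=\{|\tilde x|<1,\ |x_d|<2L\}$. Since $|Q\setminus B_n'|\to0$,
$$|\TT_Q(E_n')|\le\eta_n^{-2}|\TT_B(E_n)|+o(1)\longrightarrow0.$$
By Lemma \ref{L:qual}, a subsequence of $E_n'$ converges in $L^1(Q)$ to some $H'\in\HH$. By \eqref{e:slab}, $H'$ agrees with $H$ on $Q\cap\{|x_d|>L\}$. Hence $H'=\{x_d>p\cdot\tilde x\}$ with $|p|\le L$, and $H'$ agrees with $H$ on all of $\{|\tilde x|<1,\ |x_d|>L\}$. Using \eqref{e:slab} once more, we get $|(E_n'\triangle H')\cap B_n'|\to0$. Thus the half-space $\{x_d>\eta_n\,p\cdot\tilde x\}$ approximates $E_n$ in $B$ with error $o(\eta_n)$. This contradicts the definition of $\eta_n$.
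\end{proof}

\begin{lemma}\label{L:pair}
Let $D_1,D_2$ be disjoint Borel sets and $r>0$. There is a Borel set $E$ with $D_1\subset E\subset D_2^c$ and
$$|\TT_{B(0,r)}(E)|\ge c(d)\,r^{2d}\eps(0,r)^2.$$
\end{lemma}

\begin{proof}
We may take $r=1$. Let $\eta$ be the supremum of $\min_{H\in\HH}|(E\triangle H)\cap B|/|B|$ over all Borel sets $E$ with $D_1\subset E\subset D_2^c$. By Lemma \ref{L:quad} it suffices to show that $\eps(0,1)\le8\eta$. This is clear if $\eta\ge1/4$.

Let $\eta<1/4$. The numbers $|E\cap B|/|B|$ fill an interval, and each of them is within $\eta$ of $\{0,\frac12,1\}$. So this interval has length at most $2\eta$, which means that $|B\setminus(D_1\cup D_2)|\le2\eta|B|$. Choosing the best $H$ for $E=D_1$ now gives $\eps(0,1)\le4\eta$.
\end{proof}

\section{Almost monotonicity with remainder}\label{S:5}

In this section we work under the hypotheses of Theorem \ref{T:ACF}. If $N_r(u_i)=0$ for one $r$, then $\Phi\equiv0$ by \eqref{e:N}. So we assume that all $N_r(u_i)$ are positive.

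Let $S$ be the random walk with step density $p_1$, and put $r_m:=2^m$. We attach to each step $\xi_k$ a random \emph{level} $\ell_k\in\{-1,0,1,\dots\}$, in such a way that the pairs $(\xi_k,\ell_k)$ are independent and
\begin{equation}\label{e:level}
\P(\xi_k\in dz,\ \ell_k\ge m)=\Lambda^{-1}(r_m+|z|)^{-d-\alpha}\,dz\qquad\hbox{for }m\ge0.
\end{equation}
This is possible by the lower bound in Assumption 2. Set
$$q_m:=\P(\ell_1\ge m)=q_0r_m^{-\alpha},\qquad\zeta_m:=\min\{k\ge1:\ell_k\ge m\}.$$
Cut $\{0,1,2,\dots\}$ between $k-1$ and $k$ whenever $\ell_k\ge m$. We call the resulting intervals \emph{$m$-blocks}. The first one is $\{0,\dots,\zeta_m-1\}$, and each $(m+1)$-block is a union of $m$-blocks.

Let $\phi\ge0$ be smooth, with $\phi(0)=0$ and $\phi=1$ outside $B(0,1)$. For $\rho\ge1$, symmetry gives
$$|\E\phi(x+\xi_1/\rho)-\phi(x)|\le C\,\E\big[1\wedge|\xi_1/\rho|^2\big]\le C\rho^{-\alpha}.$$
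Hence, for every stopping time $T$ of the sequence $(\xi_k,\ell_k)$ with finite mean,
\begin{equation}\label{e:bump}
\P(|S_T|\ge\rho)\le C\rho^{-\alpha}\,\E T.
\end{equation}

We first bound $u_i$ by a survival probability. This is a discrete version of the upper estimate in the BHP; compare \cite{BKK}.

\begin{lemma}\label{L:surv}
Let $h^i_n(x):=\P(x+S_k\in D_i\hbox{ for }0\le k<\zeta_n)$. Then for $n\ge0$ and $|x|\le r_n$,
$$u_i(x)\le CN_{r_n}(u_i)\,h^i_n(x).$$
\end{lemma}

\begin{proof}
Drop the index $i$, write $N=N_{r_n}(u)$, and assume $x\in D$. Let $T$ be the minimum of $\zeta_n$ and the exit time of $x+S_k$ from $D\cap B(0,2r_n)$. Then
$$q_n\E T\le q_n\sum_{k\ge0}\P(x+S_0,\dots,x+S_k\in D,\ \zeta_n>k)=h_n(x).$$
The process $u(x+S_k)+Kk$ is a submartingale, and $u$ is bounded on $B(0,2r_n)$. Therefore
$$u(x)\le\E u(x+S_T)+K\,\E T.$$
If $u(x+S_T)>0$, then $T=\zeta_n$ or $|S_T|\ge r_n$. The first event has probability $q_n\E T$, and the second is controlled by \eqref{e:bump}. So by \eqref{e:sup},
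$$\E\big[u(x+S_T);\ |x+S_T|<4r_n\big]\le CNr_n^{-\alpha}\,\E T.$$
Conditioning on the walk before its last step, we also have
$$
\E\big[u(x+S_T);\ |x+S_T|\ge4r_n\big]\le\E T\sup_{|w|<2r_n}\int_{|y|\ge4r_n}u(y)p_1(y-w)\,dy\le CNr_n^{-\alpha}\,\E T.
$$
Since $K\le Nr_n^{-\alpha}$ and $q_n\asymp r_n^{-\alpha}$, the lemma follows.
\end{proof}

Define the events $A^i_n(y):=\{y+S_k\in D_i\hbox{ for }1\le k<\zeta_n\}$.

\begin{lemma}\label{L:entry}
For every $L\ge1$ there is $c_L>0$ such that for $0\le m\le n$ and $|y|\le Lr_m$,
$$\P\big(A^i_n(y)\,\big|\,\ell_1\ge m\big)\ge c_L\,\frac{N_{r_m}(u_i)}{N_{r_n}(u_i)}.$$
\end{lemma}

\begin{proof}
Call the left side $\pi$. Given $(\xi_1,\ell_1)$, the event $A^i_n(y)$ has probability $1$ if $\ell_1\ge n$, and probability $h^i_n(y+\xi_1)$ otherwise. By \eqref{e:level},
$$\pi\ge\frac{q_n}{q_m}=\Big(\frac{r_m}{r_n}\Big)^\alpha\qquad\hbox{and}\qquad
\pi\ge c_L\,r_m^\alpha\int\frac{h^i_n(x)\,dx}{(r_m+|x|)^{d+\alpha}}.$$
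Now estimate $N_{r_m}(u_i)$ by \eqref{e:N}. By Lemma \ref{L:surv}, the region $|x|\le r_n$ contributes at most $C_LN_{r_n}(u_i)\pi$. The region $|x|>r_n$ and the term $K_i$ contribute at most $C(r_m/r_n)^\alpha N_{r_n}(u_i)\le CN_{r_n}(u_i)\pi$.
\end{proof}

\begin{lemma}\label{L:win}
The probability $w_m$ that the first $m$-block has a winner is at least $c\,\Phi(1)/\Phi(r_m)$. Consequently,
\begin{equation}\label{e:mono}
\Phi(r)\le C\Phi(R)\qquad\hbox{for }0<r\le R.
\end{equation}
\end{lemma}

\begin{proof}
Let $a^i_k:=\P(S_1,\dots,S_k\in D_i,\ \zeta_m>k)$, with $a^i_0=1$. Then $\P(A^i_m(0))=q_m\sum_ka^i_k$. Reversing the first $k$ steps shows that
$$\P(\zeta_m=k+l+1\hbox{ and $k$ is a winner of the first $m$-block})=a^2_k\,a^1_l\,q_m.$$
These events are disjoint as $k,l\ge0$ vary. Hence
$$w_m=q_m^{-1}\,\P(A^1_m(0))\,\P(A^2_m(0)).$$
By Lemma \ref{L:entry}, $\P(A^i_m(0))\ge q_0\,\P(A^i_m(0)\,|\,\ell_1\ge0)\ge cN_1(u_i)/N_{r_m}(u_i)$. This proves the first claim. Since $w_m\le1$, inequality \eqref{e:mono} follows from \eqref{e:sup} and scaling.
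\end{proof}

To obtain the remainder, we locate a scale at which the winner is lost. Fix $n\ge1$, and let $I_*$ be the first $n$-block. Call $I\subset I_*$ \emph{dominant} if some element of $I$ beats every element of $I_*\setminus I$. For $0\le m<n$, call an $(m+1)$-block $I\subset I_*$ \emph{$m$-critical} if
\begin{itemize}
\item[(a)] $I$ is dominant;
\item[(b)] $I$ has no winner, but every $m$-block contained in $I$ has one.
\end{itemize}

\begin{lemma}\label{L:unique}
There is at most one pair $(m,I)$ such that $I$ is $m$-critical.
\end{lemma}

\begin{proof}
Let $(m,I)$ and $(m',J)$ be two such pairs, with $m'\le m$. Two dominant sets must intersect, since otherwise two indices would beat each other. So if $m'=m$, then $I=J$.

Suppose $m'<m$. Then $J$ lies in an $m$-block $I'$. This block meets $I$, so it is contained in $I$ and has a winner $k$. Let $j\in J$ beat all of $I_*\setminus J$. If $k\notin J$, then $j$ and $k$ beat each other. Hence $k\in J$, and $k$ is a winner of $J$. This contradicts (b) for $J$.
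\end{proof}

\begin{lemma}\label{L:crit}
Suppose that $\Phi(1)\ge\theta\,\Phi(r_n)$ for some $\theta>0$. Let $Z_m$ be the number of $m$-critical blocks. Then there is $c=c(d,\alpha,\Lambda,\theta)>0$ such that
$$\E Z_m\ge c\,\eps(0,r_m)^2\qquad\hbox{for }0\le m<n.$$
\end{lemma}

\begin{proof}
By \eqref{e:mono}, the numbers $\Phi(r_j)$, $0\le j\le n$, are all comparable. In particular $w_m\ge c_1>0$ by Lemma \ref{L:win}.

\emph{Step 1: property} (b). By \eqref{e:bump},
$$\P\Big(\max_{k<\zeta_m}|S_k|\ge Lr_m\Big)\le C(Lr_m)^{-\alpha}\,\E\zeta_m\le CL^{-\alpha}.$$
Fix $L\ge1$ so that the right side is at most $c_1/2$. Call an $m$-block \emph{good} if it has a winner and, during the block, the walk stays within $Lr_m$ of its position at the start of the block. This depends only on the steps inside the block, and it has probability at least $c_1/2$.

The step sequences inside the first three $m$-blocks, and the three steps $\chi_1,\chi_2,\chi_3$ (with their levels) that follow these blocks, are mutually independent. Each $\chi_j$ has the law of $\xi_1$ given $\ell_1\ge m$. Condition on the steps inside the three blocks, and assume that all three are good, with winners $k_1<k_2<k_3$. Then
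$$x:=S_{k_2}-S_{k_1}=\chi_1+y_1,\qquad y:=S_{k_3}-S_{k_2}=\chi_2+y_2,$$
where $y_1,y_2$ are fixed by the conditioning and $|y_j|\le3Lr_m$. By \eqref{e:level}, the law of $\chi_j$, restricted to the event that its level equals $m$, has density
$$\frac1{\Lambda q_m}\Big((r_m+|z|)^{-d-\alpha}-(2r_m+|z|)^{-d-\alpha}\Big).$$
This is at least $cr_m^{-d}$ for $|z|\le(3L+1)r_m$. The level of $\chi_3$ exceeds $m$ with probability $2^{-\alpha}$. Let $E$ be the set from Lemma \ref{L:pair} for the radius $r_m$. With conditional probability at least $c\,\eps(0,r_m)^2$, the steps $\chi_1,\chi_2$ have level $m$, the step $\chi_3$ has a higher level, and $(x,y)\in\TT_{B(0,r_m)}(E)$.

On this event, the first $(m+1)$-block is the union of the three $m$-blocks. Its winner could only be $k_1$, $k_2$ or $k_3$. Recall that $D_1\subset E\subset D_2^c$. There are two cases.
\begin{itemize}
\item If $x,y\in E$ and $x+y\notin E$, then $k_1$ does not beat $k_3$, $k_2$ does not beat $k_1$, and $k_3$ does not beat $k_2$.
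\item If $x,y\notin E$ and $x+y\in E$, then $k_1$ does not beat $k_2$, $k_2$ does not beat $k_3$, and $k_3$ does not beat $k_1$.
\end{itemize}
In both cases there is no winner. Also, the total displacement over the block is at most $(3L+1)r_m$. Thus the event
$$G:=\big\{\hbox{the first $(m+1)$-block satisfies (b), and }|S_{\zeta_{m+1}-1}|\le(3L+1)r_m\big\}$$
has probability at least $c\,\eps(0,r_m)^2$.

\emph{Step 2: property} (a). We ask that the left endpoint of the block beat all indices of $I_*$ outside the block.

Let $G'$ be the event that $G$ holds and $0$ beats every $l$ with $\zeta_{m+1}\le l<\zeta_n$. The steps from number $\zeta_{m+1}$ onwards are independent of the earlier ones, and they have the law of the whole sequence given $\ell_1\ge m+1$. Lemma \ref{L:entry}, applied with $y=S_{\zeta_{m+1}-1}$, gives
\begin{equation}\label{e:right}
\P(G')\ge c\,\eps(0,r_m)^2\,\frac{N_{r_{m+1}}(u_1)}{N_{r_n}(u_1)}.
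\end{equation}
Let $F_0$ be the sure event. For $k\ge1$, let $F_k$ be the event that $\zeta_n>k$, $\ell_k\ge m+1$, and $k$ beats $0,\dots,k-1$. Reversing the first $k$ steps gives
$$q_n\P(F_k)=\P\big(A^2_n(0),\ \ell_1\ge m+1,\ \zeta_n=k+1\big)\qquad\hbox{for }k\ge0.$$
Summing over $k$ and using Lemma \ref{L:entry}, we get
\begin{equation}\label{e:left}
\sum_{k\ge0}\P(F_k)\ge c\,\frac{q_{m+1}}{q_n}\,\frac{N_{r_{m+1}}(u_2)}{N_{r_n}(u_2)}.
\end{equation}
Suppose $F_k$ holds, and $G'$ holds for the steps numbered $k+1,k+2,\dots$. Then $k$ is the left endpoint of an $m$-critical block. These two events are independent. So by \eqref{e:right} and \eqref{e:left},
$$\E Z_m\ge\P(G')\sum_{k\ge0}\P(F_k)\ge c\,\eps(0,r_m)^2\,\frac{\Phi(r_{m+1})}{\Phi(r_n)}\ge c\,\eps(0,r_m)^2.$$
\end{proof}

\noindent{\bf Proof of Theorem \ref{T:ACF}.}
Put $J(r,R):=\int_r^R\eps(0,t)^2\,dt/t$. We claim that there is $L_0=L_0(d,\alpha,\Lambda)$ such that
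\begin{equation}\label{e:half}
J(r,R)\ge L_0\quad\hbox{implies}\quad\Phi(r)\le\tfrac12\Phi(R).
\end{equation}
By scaling we may take $r=1$. Suppose $\Phi(1)>\frac12\Phi(R)$, and choose $n$ with $r_n\le R<r_{n+1}$. Since $\eps\le2$, we may assume $n\ge1$. By \eqref{e:sup}, Lemma \ref{L:crit} applies with $\theta=\theta(d,\alpha,\Lambda)$. Together with Lemma \ref{L:unique}, it gives
$$c\sum_{m=0}^{n-1}\eps(0,r_m)^2\le\E\sum_{m=0}^{n-1}Z_m\le1.$$
We have $\eps(0,t)\le2^d\eps(0,r_m)$ for $r_m/2\le t\le r_m$, and $J(r_{n-1},R)\le4\log4$. Hence $J(1,R)\le C$, which proves \eqref{e:half}.

For general $r\le R$, divide $[r,R]$ into $\lfloor J(r,R)/L_0\rfloor$ intervals on which $J$ equals $L_0$ and one remaining interval. Apply \eqref{e:half} to the former and \eqref{e:mono} to the latter. The theorem follows with $\kappa=(\log2)/L_0$. \qed

\medskip
\noindent{\bf Proof of Corollary \ref{C:FH}.}
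Let $u_i=M_{D_i}$ and $\gamma_i=\gamma(D_i)$. Stopping $X$ at $t\wedge\tau_{D_i\cap B(0,\rho)}$ gives
$$u_i(x)\le P_tu_i(x)+C\,\E_x\Big[\sup_{t'\le t}|X_{t'}|^{\gamma_i};\ \tau_{B(0,\rho)}\le t\Big].$$
Since $\gamma_i<\alpha$, the last term tends to $0$ as $\rho\to\infty$. So $u_i$ is $0$-subharmonic for $X$. By homogeneity, $\Phi(r)=r^{\gamma_1+\gamma_2-\alpha}\Phi(1)$ with $0<\Phi(1)<\infty$, and $\eps(0,t)=\eps(0,1)$ for all $t$. Theorem \ref{T:ACF} yields
$$r^{\gamma_1+\gamma_2-\alpha}\le C_2\,r^{\kappa\eps(0,1)^2}\qquad\hbox{for }r\le1,$$
and we let $r\to0$. If $\gamma_1+\gamma_2=\alpha$, then $\eps(0,1)=0$. The minimizing $H$ is then a half-space, because both cones have positive measure. \qed

\section{Boundary and gradient estimates}\label{S:6}

The process $X^b$ does not have independent increments, so the preceding argument does not apply to it directly. Instead we compare its mean exit times with those of $X$ in arbitrary open sets. For $C^{1,1}$ sets such a comparison is contained in \cite{CY}. The next lemma takes the place of boundary regularity. In this section $P_t$ and $N_\rho$ refer to $X$, with $K=1$, and $B_\rho:=B(0,\rho)$.

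\begin{lemma}\label{L:reg}
Let $D$ be a bounded open set, $s:=s_D$ and $\rho>0$. Then, with $C=C(d,\alpha)$,
\begin{align}
\int_{B_\rho}|\Box_zs(y)|\,dy&\le C\rho^{d-\alpha}|z|^\alpha N_\rho(s)\qquad\hbox{for }0<|z|\le\rho,\label{e:L1}\\
N_\rho(s)\,s_{D\cap B_\rho}(0)&\le C\rho^\alpha s(0).\label{e:low}
\end{align}
\end{lemma}

\begin{proof}
Put $T:=\rho^\alpha$, $N:=N_\rho(s)$ and $\|f\|:=P_T|f|(0)$. Let $t\le T$. Since $P_ts+t-s\ge0$, \eqref{e:der} gives
$$\|P_ts-s\|\le P_{T+t}s(0)-P_Ts(0)+2t\le CNt/T.$$
We also have $\|\Box_zf\|\le C\|f\|$, and by \eqref{e:der},
$$\|\Box_zP_tf\|\le C|z|^2t^{-2/\alpha}\|f\|\qquad\hbox{for }|z|^\alpha\le t\le T.$$
Let $t_k:=2^k|z|^\alpha$, and choose $n$ with $T/2<t_n\le T$. From the decomposition
$$s=(s-P_{t_0}s)+\sum_{k=0}^{n-1}P_{t_k}(s-P_{t_k}s)+P_{t_n}s$$
we obtain
$$\|\Box_zs\|\le CN\Big(\frac{t_0}T\sum_{k\ge0}2^{k(1-2/\alpha)}+2^{-2n/\alpha}\Big)\le CN\frac{t_0}T.$$
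This implies \eqref{e:L1}, because $p_T\ge c\rho^{-d}$ on $B_\rho$.

Next, put $V:=1+\int_{|y|>\rho}s(y)|y|^{-d-\alpha}dy$. For $L\ge1$, the inequality $s\le P_ts+t$ with $t=(L\rho)^\alpha$ gives
$$\sup_{B_\rho}s\le CL^{-d}\sup_{B_\rho}s+C(L\rho)^\alpha V.$$
Taking $L$ large, we find that $\sup_{B_\rho}s\le C\rho^\alpha V$. Hence $N\le C\rho^\alpha V$ by \eqref{e:N}. On the other hand, with $\tau=\tau_{D\cap B_\rho}$, the L\'evy system of $X$ gives
$$s(0)=\E_0\tau+\E_0s(X_\tau)\ge cV\,\E_0\tau.$$
This proves \eqref{e:low}.
\end{proof}

\begin{prop}\label{P:comp}
Suppose Assumption 1 holds. There is $\rho_0=\rho_0(d,\alpha,\beta,M_1)\in(0,1]$ such that $s^b_D\le2s_D$ for every open set $D$ of diameter at most $\rho_0$.
\end{prop}

\begin{proof}
After a translation, it suffices to prove the bound at $0$ when $0\in D\subset B_{\rho_0}$. Let $s:=s_D$. This function is bounded, it is smooth in $D$, and $\Delta^{\alpha/2}s=-1$ there.

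Let $U$ be open with $0\in U$ and $\overline U\subset D$. Write $s$ as the sum of a function in $C_c^\infty(D)$ and a bounded function that vanishes near $\overline U$. Apply Dynkin's formula to the first summand and the L\'evy system to the second. This gives
$$0\le\E_0s(X^b_{\tau_U})=s(0)-s^b_U(0)+G^b_U(\mathcal S^bs)(0).$$
Let $U\uparrow D$. By quasi-left continuity $\tau_U\uparrow\tau_D$, and so
\begin{equation}\label{e:duh}
s^b_D(0)\le s(0)+G^b_D\big(|\mathcal S^bs|\big)(0).
\end{equation}

For $\rho\in\{2^{-k}\rho_0:k\ge0\}$, let
$$F_\rho(y):=\int_{\{z:\ 2\rho\le|y|\vee|z|<4\rho\}}\frac{|\Box_zs(y)|}{|z|^{d+\beta}}\,dz.$$
Since $s\le C\rho_0^\alpha$, we have $|\mathcal S^bs|\le C\rho_0^{\alpha-\beta}+C\sum_\rho F_\rho$ on $D$. The function $F_\rho$ vanishes outside $B_{4\rho}$. By \eqref{e:sup} and \eqref{e:L1},
\begin{equation}\label{e:F}
\sup_{B_{2\rho}}F_\rho\le C\rho^{-\beta}N_\rho(s),\qquad\int F_\rho\le C\rho^{d-\beta}N_\rho(s).
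\end{equation}
Let $\tau:=\tau_{D\cap B_\rho}$ and $\sigma:=s^b_{D\cap B_\rho}(0)$. By \eqref{e:exit}, $\P_0(X^b_\tau\in D)\le C\rho^{-\alpha}\sigma$. The strong Markov property and \eqref{e:green} then give
\begin{equation}\label{e:G1}
G^b_D{\bf1}_{B_{2\rho}}(0)\le\sigma+C\rho^\alpha\,\P_0(X^b_\tau\in D)\le C\sigma.
\end{equation}
Now let $2\rho\le|y|<4\rho$. The process can satisfy $|X^b_\tau-y|<\rho/2$ only by a jump of length at least $\rho/2$. By the L\'evy system,
\begin{equation}\label{e:G2}
\E_0\big[|X^b_\tau-y|^{\alpha-d};\,X^b_\tau\in D\big]\le C\rho^{-d}\sigma+\frac{C\sigma}{\rho^{d+\alpha}}\int_{B(y,\rho/2)}|w-y|^{\alpha-d}dw\le C\rho^{-d}\sigma.
\end{equation}
We use \eqref{e:G1} for the part of $F_\rho$ in $B_{2\rho}$. For the rest we use the strong Markov property at $\tau$, \eqref{e:green} and \eqref{e:G2}. With \eqref{e:F} and \eqref{e:low}, this yields
$$G^b_DF_\rho(0)\le C\rho^{-\beta}N_\rho(s)\,\sigma\le C\Theta\rho^{\alpha-\beta}s(0),\qquad\hbox{where }\ \Theta:=\sup_{0<t\le\rho_0}\frac{s^b_{D\cap B_t}(0)}{s_{D\cap B_t}(0)}.$$
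Here $\Theta<\infty$, because the numerator is at most $Ct^\alpha$ and the denominator is at least $c(t\wedge\delta_D(0))^\alpha$. Summing over $\rho$ in \eqref{e:duh}, we get
$$s^b_D(0)\le\big(1+C\rho_0^{\alpha-\beta}\Theta\big)s_D(0).$$
The same inequality holds for each $D\cap B_t$ in place of $D$, since this replacement does not increase $\Theta$. Hence $\Theta\le1+C\rho_0^{\alpha-\beta}\Theta$, and $\Theta\le2$ once $\rho_0$ is small.
\end{proof}

\noindent{\bf Proof of Theorem \ref{T:main}.}
Take $R_0:=\rho_0/4$, and assume $z_0=0$. Let $s_i:=s_{D_i\cap B_{2R}}$. By \eqref{e:exit} and Proposition \ref{P:comp},
\begin{equation}\label{e:us}
|u_i|\le C\|u_i\|_\infty R^{-\alpha}s_i\qquad\hbox{in }B_R.
\end{equation}
Apply Theorem \ref{T:ACF} to the functions $s_1,s_2$ and the process $X$. Since $s_i\le CR^\alpha$, we have $\Phi(R)\le CR^\alpha$. By \eqref{e:sup}, for $x,y\in B_r$,
\begin{equation}\label{e:NN}
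s_1(x)s_2(y)\le CN_r(s_1)N_r(s_2)\le Cr^\alpha R^\alpha\exp\Big(-\kappa\int_r^R\eps(0,t)^2\,\frac{dt}t\Big).
\end{equation}
Together with \eqref{e:us}, this is \eqref{e:main}. \qed

\begin{cor}[Two-phase gradient estimate]\label{C:grad}
In Theorem \ref{T:main}, let $u_1,u_2\ge0$ and $z_0\in\partial D_1\cap\partial D_2$. Suppose either that $b\equiv0$, or that $\alpha>1$ and $M_2^{-1}j^{a}\le j^b\le M_2j^{a}$ for some constants $a\in[0,1]$ and $M_2\ge1$. Then for $x\in D_1\cap B(z_0,r)$ and $y\in D_2\cap B(z_0,r)$,
$$
|\nabla u_1(x)|\,|\nabla u_2(y)|\le\frac{C_3\|u_1\|_\infty\|u_2\|_\infty}{\delta_{D_1}(x)\,\delta_{D_2}(y)}\Big(\frac rR\Big)^\alpha\exp\Big(-\kappa\int_r^R\eps(z_0,t)^2\,\frac{dt}t\Big),
$$
where $C_3=C_3(d,\alpha,\beta,M_1,M_2)$.
\end{cor}

\begin{proof}
A non-negative function that is harmonic in an open set $D$ satisfies $|\nabla u|\le Cu/(1\wedge\delta_D)$. This is proved in \cite{BKN} in the first case and in \cite[Theorem 1.4]{CRY} in the second. (We use the latter only for $\alpha>1$, since its proof integrates $|y|^{\alpha-1-d}$ near the origin.) Now apply \eqref{e:main}.
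\end{proof}

For Theorem \ref{T:rect} we need two results from geometric measure theory. For a finite measure $\mu$, let
$$\mathsf D_\mu(x,t):=\inf_\Pi\ t^{-d-1}\int_{B(x,t)}{\rm dist}(y,\Pi)^2\,\mu(dy),$$
where $\Pi$ ranges over affine hyperplanes.
\begin{itemize}
\item \emph{The discrete Reifenberg theorem} \cite{NV}. There are $\eta_0,A_0>0$, depending only on $d$, with the following property. Let $\mu$ give mass $r^{d-1}$ to each of finitely many $2r$-separated points, and let $t_0\ge r$. If
$$\int_{B(w,\rho)}\int_0^\rho\mathsf D_\mu(x,t)\,\frac{dt}t\,\mu(dx)\le\eta_0\rho^{d-1}$$
for all balls $B(w,\rho)\subset B(x_0,2t_0)$, then $\mu(B(x_0,t_0))\le A_0t_0^{d-1}$.
\item \emph{The Azzam--Tolsa theorem} \cite{AT}. Let $F$ be a Borel set with finite Hausdorff measure $\mathcal H^{d-1}(F)$, and let $\mu=\mathcal H^{d-1}|_F$. If $\int_0^1\mathsf D_\mu(x,t)\,dt/t<\infty$ for $\mu$-a.e.\ $x$, then $F$ is $(d-1)$-rectifiable.
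\end{itemize}

\noindent{\bf Proof of Theorem \ref{T:rect}.}
Let $z\in\Sigma$. Theorem \ref{T:main}, with center $z$ and with $R/2$ in place of $R$, shows that $\int_0^1\eps(z,t)^2dt/t<\infty$. Hence $\eps(z,t)\to0$ as $t\to0$. By continuity in $t$, the density of $D_1$ at $z$ exists and equals $0$, $1/2$ or $1$, and the densities of $D_1$ and $D_2$ add up to $1$.

Suppose that $D_i$ has density $0$ at $z$, and move $z$ to the origin. Let $s_1,s_2$ be as in the proof of Theorem \ref{T:main}. For $0<\lambda<1$, the inequality $s_i\le P_ts_i+t$ with $t=\lambda r^\alpha$, together with \eqref{e:N} and \eqref{e:sup}, gives
$$\sup_{B_r}s_i\le C\Big(\lambda+\lambda^{-d/\alpha}r^{-d}|D_i\cap B_{2r}|\Big)N_r(s_i).$$
So $\sup_{B_r}s_i=o(N_r(s_i))$ as $r\to0$. By \eqref{e:us} and \eqref{e:NN}, this contradicts $z\in\Sigma$. Thus both densities equal $1/2$.

Define $\bar\eps$ in the same way as $\eps$, but with $H$ restricted to half-spaces. For $z\in\Sigma$ we have $\bar\eps(z,t)=\eps(z,t)$ when $t$ is small. Hence, for any $\eta>0$, the set $\Sigma$ is covered by the closed sets
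$$\Sigma_k:=\Big\{z:\int_0^{1/k}\bar\eps(z,t)^2\,\frac{dt}t\le\eta\Big\},\qquad k\ge1.$$
Let $F$ be the intersection of $\Sigma_k$ with a closed ball of radius $1/(8k)$. It suffices to show that $F$ is rectifiable when $\eta=\eta(d)$ is small.

Let $|x-y|<t$, and let $\Pi$ be the boundary of the optimal half-space for $\bar\eps(x,2t)$. Comparing the volume fractions of this half-space and of $D_1$ in $B(y,t)$, we find that
$${\rm dist}(y,\Pi)\le Ct\big(\bar\eps(x,2t)+\bar\eps(y,t)\big).$$
Let $r\ge0$. Suppose that $\mu$ is carried by $F$, that $\mu(B(x,t))\le At^{d-1}$ for all $x$ and all $t\ge r$, and that $\mathsf D_\mu(\cdot,t)=0$ for $t<r$. Then Fubini's theorem gives
\begin{equation}\label{e:carl}
\int_{B(w,\rho)}\int_0^\rho\mathsf D_\mu(x,t)\,\frac{dt}t\,\mu(dx)\le CA^2\eta\,\rho^{d-1}\qquad\hbox{for }w\in\R^d,\ \rho\le\frac1{2k}.
\end{equation}
Choose $\eta$ so that $C(A_0+1)^2\eta\le\eta_0$.

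Let $r<1/(4k)$, and let $\mu$ give mass $r^{d-1}$ to finitely many $2r$-separated points of $F$. We claim that $A=A_0$ is admissible, and we argue by induction on the number of points. Adding a point raises the best constant $A$ to at most $A_0+1$. Then \eqref{e:carl} and the discrete Reifenberg theorem restore the constant $A_0$ for all radii up to $1/(4k)$. This covers larger radii too, since $F$ lies in a ball of radius $1/(4k)$.

Taking maximal separated sets and letting $r\to0$, we obtain $\mathcal H^{d-1}(F\cap B(x,t))\le Ct^{d-1}$ for all $x$ and $t$. So \eqref{e:carl} applies to $\mu=\mathcal H^{d-1}|_F$ with $r=0$, and the Azzam--Tolsa theorem shows that $F$ is rectifiable. \qed

\section{Examples}\label{S:7}

\begin{example}[The exponent $\alpha$ is optimal]
Let $D_1=\{x_d>0\}$, $D_2=\{x_d<0\}$ and $Y=X$. For $u_1=(x_d^+)^{\alpha/2}$ and $u_2=(x_d^-)^{\alpha/2}$, the function $\Phi$ is a positive constant. When $b\equiv0$, the BHP \cite{Bo} shows that positive harmonic functions as in Theorem \ref{T:main} are comparable to these two near $z_0=0$. So the power $r^\alpha$ in \eqref{e:main} is attained.
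\end{example}

\begin{example}[The exponent $2$ is optimal]
For small $|t|$, let $\Gamma_t$ be the circular cone of half-aperture $\pi/2+t$ around the positive $x_d$-axis. The cones $D_1=\Gamma_t$ and $D_2=-\Gamma_{-t}$ are disjoint, and $\eps(0,1)\asymp|t|$.

We use the variational description of $\gamma=\gamma(\Gamma_t)$ from \cite{TTV}. The number $\gamma(\gamma+d-\alpha)$ is the minimum of
$$\int_{S^d_+}x_{d+1}^{1-\alpha}|\nabla f|^2\Big/\int_{S^d_+}x_{d+1}^{1-\alpha}f^2$$
over functions $f$ on the upper unit hemisphere $S^d_+\subset\R^{d+1}$ that vanish on the part of the equator outside $\Gamma_t$. Transplant the minimizer for $t=0$ by a smooth family of M\"obius maps of $S^d_+$ that carry the equatorial cap of $\Gamma_0$ onto that of $\Gamma_t$. These maps multiply the weight and the metric by smooth positive factors, so the resulting quotient is smooth in $t$. Hence $\gamma(\Gamma_t)\le\alpha/2+at+Ct^2$ for some $a\in\R$. Adding the bounds for $t$ and $-t$ gives
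$$\gamma(D_1)+\gamma(D_2)\le\alpha+Ct^2.$$
Thus $\eps^2$ cannot be replaced by a lower power of $\eps$ in Corollary \ref{C:FH} or in Theorem \ref{T:ACF}. By the BHP, the same is true in Theorem \ref{T:main}.
\end{example}

\begin{example}[Arbitrary stable processes]
Let $Y$ be strictly $\alpha$-stable, where now $0<\alpha\le2$. It may be non-symmetric, and its L\'evy measure may be singular. Let $u_1,u_2$ be locally bounded, $0$-subharmonic and homogeneous of degrees $\gamma_1,\gamma_2\ge0$, with $u_1u_2\equiv0$ and $\E u_i(Y_1)>0$. Then
$$\gamma_1+\gamma_2\ge\alpha.$$
Indeed, suppose not. Then $\gamma_i<\alpha$, so $\E\sup_{t\le1}|Y_t|^{\gamma_i}<\infty$. Theorem \ref{T:Levy} with $t=1/m$ shows that $m^{1-(\gamma_1+\gamma_2)/\alpha}$ is bounded in $m$, which is false. For Brownian motion this is a short proof of the classical inequality of \cite{FH}.
\end{example}

\end{document}
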